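\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\fbar}{\overline f}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\title{Non-Bernoullicity and Non-Classifiability of Kolmogorov Poisson Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question of whether a stationary infinitely divisible process with the Kolmogorov property must be isomorphic to a Bernoulli shift. This is true for Gaussian processes and for Poisson systems of independent Markov particles. We show that it is false in general. There are continuum many pairwise non-Kakutani equivalent Poisson suspensions that are Kolmogorov and not loosely Bernoulli. The same holds for symmetric $\alpha$-stable processes for every $\alpha<2$, and for infinitely divisible processes with any prescribed non-Gaussian marginal. Moreover, we prove that the isomorphism relation on Kolmogorov Poisson suspensions is not Borel.
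\end{abstract}

\maketitle

\section{Introduction}

A basic question in ergodic theory, dating back to A.~Kolmogorov's introduction of entropy, is when a Kolmogorov automorphism ($K$-automorphism) is isomorphic to a Bernoulli shift. D.~Ornstein \cite{Or73} showed that this is not always so. Nevertheless, the two properties coincide in the classical families of stationary processes, such as Markov chains with countably many states and Gaussian processes (see \cite{Or74}).

The natural family containing the Gaussian processes is that of the \emph{infinitely divisible} processes, whose finite-dimensional distributions are all infinitely divisible. It includes the stable processes. G.~Maruyama \cite{Ma} represented such a process as a Gaussian process plus an independent sum over the points of a Poisson process. The underlying dynamical object is the \emph{Poisson suspension} $T_*$ of an automorphism $T$ of an infinite measure space. It describes infinitely many particles that are placed according to a Poisson process and are each moved by $T$.

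The lower part of the ergodic hierarchy is well understood for these systems. Mixing was characterized in \cite{Ma}, and ergodicity is equivalent to weak mixing \cite{RZ} (see \cite{CHW} for stable processes and \cite{AR} for general groups). E.~Roy \cite{Ro} proved that $T_*$ is Bernoulli if $T$ is dissipative, and that it is $K$ if $T$ is remotely infinite. The entropy and the Pinsker factor of $T_*$ are studied in \cite{JMRR}. For conservative $T$, the Bernoulli property was established for random walks by S.~Kalikow \cite{Ka} and for Markov chains by G.~Grabinsky \cite{Gr}; see also \cite{GL}. To our knowledge, every $K$ Poisson suspension whose isomorphism type has been determined is Bernoulli, and the following questions were open:
\begin{itemize}
\item Is every $K$ Poisson suspension Bernoulli?
\item Is every stable, or infinitely divisible, $K$-process Bernoulli?
\item If not, can these suspensions be classified up to isomorphism?
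\end{itemize}
We answer all three in the negative.

Our method comes from the proof by M.~Gerber and P.~Kunde \cite{GK} that isomorphism of $K$-automorphisms is not Borel. They start with a hierarchy of words arranged in the patterns of J.~Feldman \cite{Fe}. They add independent random symbols, called shadings, and skip the shaded positions. By a theorem of I.~Meilijson \cite{Me}, this random change of speed produces the $K$-property. The main point of \cite{GK} is that the randomness does not erase the difference between distinct patterns. We apply this idea to the motion of a single particle, so that every particle has its own shading.

The difficulty in our setting is that a single particle is visible only at a set of times of density zero. At larger scales, more and more particles are interleaved, and any one of them can be replaced at negligible cost in the $\fbar$ distance. We therefore need estimates that treat all particles at once (Lemma~\ref{lem:scene}). For the anti-classification result, we replace the reshuffling argument of \cite{GK} by a random choice of patterns. This forces an arbitrary isomorphism of suspensions to match particles with particles.

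\section{Statement of Results and Outline of Proofs}

\subsection{Results for Poisson suspensions}
Two ergodic automorphisms of probability spaces are \emph{Kakutani equivalent} if they have isomorphic first return maps to sets of positive measure. An automorphism of positive entropy is \emph{loosely Bernoulli} if it is Kakutani equivalent to a Bernoulli shift \cite{Fe,ORW}. We call an uncountable family of ergodic automorphisms \emph{scattered} if, for every ergodic automorphism $Q$, only countably many members are factors of automorphisms Kakutani equivalent to $Q$.

\begin{maintheorem}\label{A}
There is a family, indexed by $\{0,1\}^{\N}$, of conservative ergodic automorphisms of infinite measure spaces whose Poisson suspensions are $K$ and form a scattered family.
\end{maintheorem}

Every Bernoulli shift is a factor of the one with infinite entropy. Taking $Q$ to be that shift, and then taking $Q$ in the family, we obtain the following.

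\begin{cor*}
There are continuum many pairwise non-Kakutani equivalent Poisson suspensions that are $K$ and not loosely Bernoulli (and therefore not Bernoulli).
\end{cor*}

Let $\Aut(\mu)$ be the Polish group of automorphisms of a standard non-atomic probability space, and let $\mathcal E$ be the set of its ergodic elements. Let $\mathcal P\subset\mathcal E$ consist of the $K$-automorphisms that are isomorphic to the Poisson suspension of a conservative ergodic automorphism. Let $\mathcal{T}rees$ be the Polish space of trees on $\N$ with arbitrarily long branches. The trees with an infinite branch form a complete analytic set \cite[Section~27]{Ke}.

\begin{maintheorem}\label{B}
There are Borel maps $\Phi_1,\Phi_2:\mathcal{T}rees\to\Aut(\mu)$ with values in $\mathcal P$ such that $\Phi_1(\mathcal T)$ and $\Phi_2(\mathcal T)$ are isomorphic if and only if $\mathcal T$ has an infinite branch. Hence no Borel subset of $\Aut(\mu)\times\Aut(\mu)$ agrees with the isomorphism relation on $\mathcal P\times\mathcal P$.
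\end{maintheorem}

This follows from a more explicit statement. In Section~\ref{sec:con} we define a Cantor space $\Theta$ with its coin-tossing measure, and automorphisms $T^{R,\theta}$ for $R\in\mathcal E$ and $\theta\in\Theta$.

\begin{maintheorem}\label{C}
The map $(R,\theta)\mapsto T^{R,\theta}_*$ is Borel and takes values in $\mathcal P$. There are sets $\Theta(R)\subset\Theta$ of full measure, with $\{(R,\theta):\theta\in\Theta(R)\}$ Borel, such that for $\theta\in\Theta(R)\cap\Theta(R')$,
\[
T^{R,\theta}_*\cong T^{R',\theta}_*\quad\text{if and only if}\quad R\cong R'.
\]
\end{maintheorem}

\begin{proof}[Proof of Theorem~\ref{B}]
M.~Foreman, D.~Rudolph, and B.~Weiss \cite{FRW} constructed a continuous map $\mathcal T\mapsto R$ from $\mathcal{T}rees$ to $\mathcal E$ such that $R\cong R^{-1}$ if and only if $\mathcal T$ has an infinite branch. A Borel set whose sections have positive measure has a Borel uniformization \cite[18.7]{Ke}. Thus we can choose $\theta\in\Theta(R)\cap\Theta(R^{-1})$ as a Borel function of $\mathcal T$. Put $\Phi_1(\mathcal T)=T^{R,\theta}_*$ and $\Phi_2(\mathcal T)=T^{R^{-1},\theta}_*$.
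\end{proof}

\subsection{Results for infinitely divisible processes}
We attribute to a stationary process the ergodic properties of its shift.

\begin{maintheorem}\label{D}
Each of the following classes contains a scattered family of $K$-processes indexed by $\{0,1\}^{\N}$, and therefore contains $K$-processes that are not loosely Bernoulli:
\begin{enumerate}
\item[(a)] the stationary infinitely divisible processes with marginal $F$, where $F$ is any infinitely divisible law on $\R$ with nonzero L\'evy measure;
\item[(b)] the stationary symmetric $\alpha$-stable processes, where $0<\alpha<2$.
\end{enumerate}
\end{maintheorem}

An infinitely divisible process with Gaussian marginals is Gaussian. If it is $K$, then its spectral measure is absolutely continuous. It is then a factor of an i.i.d.\ process, and hence Bernoulli \cite{Or74}. So Theorem~\ref{D} is sharp.

\begin{cor*}
A nondegenerate infinitely divisible law $F$ is Gaussian if and only if every stationary infinitely divisible $K$-process with marginal $F$ is Bernoulli.
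\end{cor*}

Theorems~\ref{A}, \ref{D}, and \ref{C} are proved in Sections~\ref{sec:A}, \ref{sec:D}, and \ref{sec:C}, respectively. The last two of these sections are independent of each other.

\section{Preliminary material}

\subsection{Poisson suspensions}
Let $T$ be an automorphism of a standard $\sigma$-finite space $(\Omega,m)$. Let $\omega$ be a Poisson process with intensity $m$ and law $\Prob$. Its points are called \emph{particles}, and $T_*$ applies $T$ to each of them. We use two standard results.

\begin{fact}[Mecke's formula; see \cite{LP}]\label{mecke}
For measurable $G\ge0$,
\[
\E\sum_{p\in\omega}G(p,\omega-\delta_p)=\int\E\,G(p,\omega)\,dm(p).
\]
\end{fact}

\begin{fact}[\cite{FW}]\label{mult}
The product of a conservative ergodic automorphism of a $\sigma$-finite space and a mixing automorphism of a probability space is conservative and ergodic.
\end{fact}

Give $\{1,2\}^{\Z}$ the $(1/2,1/2)$-Bernoulli measure, and let $\sigma$ be the shift. For an automorphism $S$ of a $\sigma$-finite space $\Xi$, define the \emph{shaded version} of $S$ on $\{1,2\}^{\Z}\times\Xi$ by
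\[
T(b,\xi)=(\sigma b,S^{b_0}\xi).
\]
The second part of the next lemma combines the argument of \cite{Me} with the criterion of \cite{Ro}.

\begin{lem}\label{lem:K}
If $S$ is conservative and ergodic, then so is $T$. If $S$ has no nonzero invariant function in $L^2$, then $T_*$ is $K$.
\end{lem}

\begin{proof}
The tower $B$ of height $b_0$ over $\sigma$ is a mixing Markov shift, and $T$ is the first return map of $B\times S$ to the product of the base of $B$ with $\Xi$. So the first assertion follows from Fact~\ref{mult}.

Let $\mathcal F$ be generated by $\xi,b_0,b_1,\dots$, and let $\mathcal F_n=T^{-n}\mathcal F$. These $\sigma$-algebras are $\sigma$-finite, they decrease with $n$, and together they generate. Write $g_n$ for the conditional expectation of $g\in L^2$ given $\mathcal F_n$. Suppose $g=g'(b_{-j},\dots,b_{j-1})g''(\xi)$. Then there is $h\in L^2(\Xi)$ such that for $n\ge j$,
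\[
g_n=(P^{n-j}h)(S^{b_0+\dots+b_{n-1}}\xi),\qquad Ph=\tfrac12(h\circ S^{-1}+h\circ S^{-2}).
\]
Since $|\lambda+\lambda^2|<2$ for $\lambda\neq1$ on the unit circle, the spectral theorem gives $\|g_n\|_2\to0$ as $n\to\infty$. By density this holds for all $g\in L^2$.

Let $\mathcal F_n^*=T_*^{-n}\mathcal F_0^*$ be generated by the counts $\omega(C)$, $C\in\mathcal F_n$. These $\sigma$-algebras also decrease and together generate. The functions
\[
\mathrm{Exp}(g)=e^{-\int g}\prod_{p\in\omega}(1+g(p)),
\]
with $g$ bounded and integrable, span a dense subspace of $L^2(\Prob)$. By the marking theorem for Poisson processes, $\E[\mathrm{Exp}(g)\mid\mathcal F^*_n]=\mathrm{Exp}(g_n)$. This function has variance $e^{\|g_n\|_2^2}-1\to0$. Therefore $\bigcap_n\mathcal F_n^*$ is trivial.
\end{proof}

\subsection{The $\fbar$ distance}
For two strings $y,y'$ of length $n$, let $\Ham(y,y')$ be the number of positions at which they differ. Let $\fbar(y,y')=1-s/n$, where $s$ is the length of a longest common subsequence. Then $\fbar$ is a metric, and $\fbar\le\Ham/n$.

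\begin{defn}
A family of ergodic processes $Y^\theta$ in one finite alphabet $\Lambda$ is \emph{$\delta$-separated} if there are sets $G_\theta\subset\Lambda^{\N}$, of full measure for $Y^\theta$, such that
\[
\liminf_{n\to\infty}\fbar(y_0\dots y_{n-1},y'_0\dots y'_{n-1})\ge\delta
\]
whenever $y\in G_\theta$, $y'\in G_{\theta'}$, and $\theta\ne\theta'$.
\end{defn}

The following is an $\fbar$ version of a familiar separability argument for the $\overline d$ metric (see \cite{Sh}).

\begin{lem}\label{lem:sep}
An uncountable $\delta$-separated family with $\delta>0$ is scattered. So is any family of ergodic automorphisms having these processes as respective factors.
\end{lem}

\begin{proof}
Suppose $Y^\theta$ is a factor of $Q'$, where the first return maps $Q'_{B}$ and $Q_A$ are isomorphic. For $x\in A$, let $v_\theta(x)$ be the $Y^\theta$-name read from the corresponding point of $B$ until just before its return to $B$. Off $A$, let $v_\theta(x)$ be the empty word. Then $0<\int|v_\theta|<\infty$, and the concatenation $v_\theta(x)v_\theta(Qx)\cdots$ lies in $G_\theta$ for almost every $x$.

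The distance $D(v,v')=\int_{\{v\ne v'\}}(|v|+|v'|)$ is separable, because it is an $L^1$ distance between $\ell^1$-valued functions. If there were uncountably many such $\theta$, we could find $\gamma>0$ and $\theta\ne\theta'$ with
\[
\int|v_\theta|\ge\gamma,\qquad\int|v_{\theta'}|\ge\gamma,\qquad D(v_\theta,v_{\theta'})<\delta\gamma .
\]
Concatenate the first $j$ words on each side, match the words that agree, and cut both strings to the shorter length. By the ergodic theorem, this length is at least $j\gamma-o(j)$, and at most $jD(v_\theta,v_{\theta'})+o(j)$ symbols of each string are unmatched. This contradicts $\delta$-separation. The last assertion follows because a factor of a factor is a factor.
\end{proof}

\subsection{Feldman patterns}\label{sub:F}
For $k\ge1$ put
\[
M_k=3k\,2^{k+7},\qquad q_{k-1}=2M_k^3,\qquad N_k=q_{k-1}^{2q_k},\qquad n_k=N_1\cdots N_k,
\]
and put $n_0=1$. For $k\ge0$ let $A_k=\{1,\dots,q_k\}$. For $k\ge1$ and $0\le r<2q_k$, the \emph{Feldman pattern with index $r$} is the word
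\[
u_k(r)=\big(1^{q^r}2^{q^r}\cdots q^{q^r}\big)^{N_k/q^{r+1}},\qquad q=q_{k-1},
\]
where exponents denote repetition. It has length $N_k$ and contains all symbols of $A_{k-1}$ equally often. The \emph{type} of the index $r$ is $\lfloor r/2\rfloor+1\in A_k$, and its \emph{bit} is $r\bmod 2$.

\begin{lem}[cf.\ \cite{Fe}]\label{lem:F}
Let $r<r'$, and repeat each symbol of $u_k(r)$ and $u_k(r')$ exactly $n$ times. A common subsequence of the resulting words has length at most $2nN_k/q_{k-1}$.
\end{lem}

\begin{proof}
The second word has $N_k/q^{r'}$ constant runs, and these are matched into disjoint intervals of the first word. An interval $I$ of the first word contains at most $|I|/q+nq^r$ copies of any one symbol. The total is at most $nN_k/q+nq^rN_k/q^{r'}\le 2nN_k/q$.
\end{proof}

\section{Construction of the transformations $T^{R,\theta}$}\label{sec:con}

\subsection{The hierarchy and the marks}
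Let $\Theta=\prod_{k\ge1}\{0,1\}^{A_k}$. For $\theta\in\Theta$, let $O$ be the set of sequences $x=(a_0;a_1,j_1;a_2,j_2;\dots)$ such that $a_k\in A_k$, $0\le j_k<N_k$, and
\[
a_{k-1}\text{ is the symbol in position $j_k$ of }u_k\big(2a_k-2+\theta_k(a_k)\big).
\]
We call $a_k$ the \emph{$k$-type} of $x$ and write $x_{\ge k}=(a_k;a_{k+1},j_{k+1};\dots)$. The patterns contain all symbols equally often. Hence there is a unique probability measure on $O$ for which every $(a_k,j_1,\dots,j_k)$ is uniformly distributed. Under this measure, $(j_1,\dots,j_k)$ is independent of $x_{\ge k}$, and $a_k$ is independent of $x_{\ge k+1}$.

Let $k(x)$ be the least $k$ with $j_k<N_k-1$. The automorphism $S_0$ of $O$ increases $j_{k(x)}$ by one, sets the earlier $j_i$ to zero, keeps $x_{\ge k(x)}$, and recomputes the earlier types. Its orbits split into \emph{$k$-blocks} of $n_k$ consecutive points, on which $x_{\ge k}$ is constant and $(j_1,\dots,j_k)$ takes all values. For $k\ge1$, a $k$-block has \emph{index} $2a_k-2+\theta_k(a_k)$. It consists of $N_k$ blocks of level $k-1$, its \emph{children}, whose types spell the pattern with that index.

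Let $e(a)\in\{0,1\}$ be the parity of $a$, and let $s_k(x)=\sum_{i<k}e(a_i)$. If the $k$-types of $x$ and $x'$ agree for all large $k$, put
\[
d(x,x')=\lim_k\big(s_k(x')-s_k(x)\big).
\]
Let $R$ be either an ergodic automorphism of a standard probability space $(Z,\nu)$, possibly a single point, or the translation $n\mapsto n+1$ of $\Z$. Define
\[
S_0^R(x,z)=\big(S_0x,R^{d(x,S_0x)}z\big).
\]
We call $z$ the \emph{mark}. This way of carrying $R$ along a cocycle is that of Rokhlin extensions (see \cite{LL}).

\begin{lem}\label{lem:erg}
$S_0^R$ is conservative and ergodic.
\end{lem}

\begin{proof}
First let $R$ be the translation, and let $g$ be a bounded invariant function. For each $k$ we can write $g(x,n)=G_k(x_{\ge k},n-s_k(x))$. Let $h_k(n)$ be the mean of $G_k(\cdot,n)$. Since $a_k$ is independent of $x_{\ge k+1}$ and $q_k$ is even,
\[
h_k(n)=\tfrac12\big(h_{k+1}(n)+h_{k+1}(n-1)\big).
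\]
Iterating $j$ times gives $|h_k(n)-h_k(n-1)|=O(j^{-1/2})$. So all the $h_k$ are equal to one constant. The conditional expectation of $g(\cdot,n)$ given $(a_k,j_1,\dots,j_k)$ is $h_{k+1}(n-s_{k+1}(x))$. By martingale convergence, $g$ is constant.

For general $R$ and invariant $g$, apply this to $(x,n)\mapsto g(x,R^nz)$. It shows that $g$ is an $R$-invariant function of $z$, hence constant. Finally, an ergodic automorphism of a non-atomic space is conservative.
\end{proof}

\subsection{Spacers and shadings}
Put $L=3q_0+1$ and $\ell_k=Ln_k$. Let $S$ be the tower over $S_0^R$ with height function
\[
\varrho(x)=2\sum_{i=0}^{k(x)-1}\ell_i .
\]
Thus every $i$-block is followed by $2\ell_i$ additional spacers. We have $\int\varrho=\sum_i2L=\infty$. A point of the tower is written $(x,h,z)$ with $0\le h<\varrho(x)$, and it inherits the types of $x$.

We define $T=T^{R,\theta}$ to be the shaded version of $S$, and we denote its space by $\Omega$. By Lemmas~\ref{lem:K} and \ref{lem:erg}, $T$ is conservative and ergodic. When $R$ acts on a probability space, $T_*$ is $K$ as well. Note that $T$ changes the mark of $p$ by $R^{d(p,Tp)}$.

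\begin{rem}\label{rem:coord}
In the coordinates $(b,j_1,\dots,j_k,x_{\ge k},h,R^{-s_k(x)}z)$, neither $T$ nor its invariant measure involves $\theta_1,\dots,\theta_k$. To recover the original coordinates of a point, we need $\theta_1,\dots,\theta_{k-1}$ and the single bit $\theta_k(a_k)$.
\end{rem}

\subsection{Emissions}
From now on $R$ acts on a probability space unless we say otherwise. A particle $p$ \emph{emits at time $t$} if $T^tp=(b,\xi)$ and one of $\xi,\dots,S^{b_0-1}\xi$ lies in the base of the tower. Each base point on the $S$-orbit of the particle gives exactly one emission, which inherits the types and blocks of that point. We scale the invariant measure $m$ so that the set of points emitting at time $0$ has measure $\kappa$, where $0<\kappa\le1/L$.

Base points in different $k$-blocks are at least $2\ell_k$ steps of $S$ apart. Base points in one $k$-block are at most $\sum_{i<k}2\ell_in_k/n_i=2k\ell_k$ steps apart. A particle moves one or two steps per unit of time, so the following hold for every shading $b$.
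\begin{enumerate}
\item[(E1)] Emissions of one particle in different $k$-blocks are at least $\ell_k$ apart in time.
\item[(E2)] The emissions of one $k$-block are at most $2k\ell_k$ apart in time.
\end{enumerate}
First emissions of $k$-blocks occur in $\omega$ at rate $\kappa/n_k$. Hence (E2) gives:
\begin{enumerate}
\item[(E3)] The expected number of $k$-blocks of $\omega$ with an emission in a given interval of $\Delta$ integers is at most $\kappa(\Delta+2k\ell_k)/n_k$.
\end{enumerate}

Let $\Lambda=A_0\cup\{*\}$. We set $Y_t=a$ if exactly one particle of $\omega$ emits at time $t$ and this emission has $0$-type $a$. Otherwise we set $Y_t=*$. The \emph{emission process} $Y$ is a factor of $T_*$, and
\begin{equation}\label{eq:rate}
\Prob(Y_0\ne*)=\kappa e^{-\kappa}\ge\kappa/2 .
\end{equation}

\section{Proof of Theorem \ref{A}}\label{sec:A}

\subsection{Matching two superpositions}
We formulate the main estimate without reference to $\theta$ or to the shadings.

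\begin{defn}
An \emph{abstract $k$-block} is a strictly increasing sequence of $n_k$ times, called emissions, with the following labels. Each emission has a type in $A_0$. For $1\le i\le k$, each of the $n_k/n_i$ consecutive groups of $n_i$ emissions, called $i$-blocks, has an index $r$, and the types of its children spell $u_i(r)$. A \emph{$k$-scene} $\mathcal C$ is a finite family of abstract $k$-blocks. Its name $Y(\mathcal C)$ is defined in the same way as $Y$.
\end{defn}

Let $J=[0,n)$, where $\ell_k$ divides $n$. For $i\le k$, an \emph{$i$-window} is an interval $[j\ell_i,(j+1)\ell_i)\subset J$. It is \emph{occupied} if it contains an emission. It is \emph{crowded} if it contains emissions of more than $M_i$ different $i$-blocks. Let $c_i$ be the number of emissions in crowded $i$-windows, and let $o_i$ be the number of occupied $i$-windows. Define
\[
\cost(\mathcal C)=\sum_{i=1}^k\Big(c_i+\frac{2M_i^2n_i}{q_{i-1}}\,o_i\Big).
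\]

\begin{lem}\label{lem:scene}
Let $\mathcal C,\mathcal C'$ be $k$-scenes. Let $\mathcal M\subset J\times J$ be a set of pairs $(t,t')$, strictly increasing in both coordinates, with $Y(\mathcal C)_t=Y(\mathcal C')_{t'}\ne*$. Then for all but at most $\cost(\mathcal C)+\cost(\mathcal C')$ of these pairs, the two emissions lie in $k$-blocks with the same index.
\end{lem}

\begin{proof}
Say that a pair \emph{fails at level $i$} if $i\ge1$ is the least level at which its two blocks have different indices. The two emissions then have the same $(i-1)$-type. At most $c_i+c_i'$ pairs have an emission in a crowded $i$-window.

Now consider the pairs of $i$-windows that contain an element of $\mathcal M$. They form a chain in the product order, so there are at most $o_i+o_i'$ of them. A pair of uncrowded windows involves at most $M_i^2$ pairs of $i$-blocks. By Lemma~\ref{lem:F} with $n=n_{i-1}$, one pair of $i$-blocks carries at most $2n_i/q_{i-1}$ elements of $\mathcal M$ that fail at level $i$. Summing over $i$ gives the result.
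\end{proof}

Let $\mathcal C(\omega)$ be the scene formed by the $k$-blocks of $\omega$ that have an emission in $J$.

\begin{lem}\label{lem:cost}
$\E\cost(\mathcal C(\omega))\le\kappa|J|/64$.
\end{lem}

\begin{proof}
By (E3), the expected number of $i$-blocks emitting in a given $i$-window is at most $3i\kappa L\le3i$. By (E1), each particle contributes at most one of them. Fact~\ref{mecke} and Markov's inequality give $\E c_i\le\kappa|J|\cdot3i/M_i$. Also
\[
\E o_i\le\frac{|J|}{\ell_i}\,3i\kappa L=\frac{3i\kappa|J|}{n_i}.
\]
Since $q_{i-1}=2M_i^3$, the $i$th term of the cost has mean at most $2\kappa|J|\cdot3i/M_i=2^{-i-6}\kappa|J|$.
\end{proof}

\subsection{A separated family}
Let $\Theta_c\cong\{0,1\}^{\N}$ be the set of $\theta$ for which every $\theta_k$ is a constant function. Take $R$ to act on a single point, and write $Y^\theta$ for the emission process.

\begin{prop}\label{prop:sep}
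The family $(Y^\theta)_{\theta\in\Theta_c}$ is $(2\kappa/5)$-separated.
\end{prop}

\begin{proof}
All powers of $T_*$ are ergodic. So for almost every $\omega$, the density of times with $Y_t\neq*$ is at least $\kappa/2$ by \eqref{eq:rate}. By Lemma~\ref{lem:cost}, we also have, for every $k$,
\[
\lim_{|J|\to\infty}\cost(\mathcal C(\omega))/|J|\le\kappa/64 .
\]
Let $G_\theta$ be the set of forward names of such $\omega$.

If $\theta\neq\theta'$, there is a level $k$ at which all bits differ. Then no $k$-block for $\theta$ has the same index as a $k$-block for $\theta'$. By Lemma~\ref{lem:scene}, a common subsequence of the first $n$ symbols of $y\in G_\theta$ and $y'\in G_{\theta'}$ contains at most $\kappa n/32+o(n)$ symbols other than $*$. Hence it omits at least $(\kappa/2-\kappa/32)n-o(n)$ symbols of $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The automorphisms $T^{R,\theta}$, $\theta\in\Theta_c$, are conservative and ergodic, and their suspensions are $K$. Apply Proposition~\ref{prop:sep} and Lemma~\ref{lem:sep}.
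\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:D}

We keep $\theta\in\Theta_c$ and the trivial $R$. Let $m_1$ be the multiple of $m$ for which the emission rate is $1$. Define $f:\Omega\to\{0,1\}$ as follows. If $p$ has an emission of $0$-type $a$ at time $t$, then $f(T^sp)=1$ for $t\le s<t+a$. At all other times $f(T^sp)=0$. By (E1) these intervals are disjoint, so $m_1(f=1)=(q_0+1)/2$.

Given a L\'evy measure $\lambda$ on $\R$, take a Poisson process on $\Omega\times\R$ with intensity $m_1\times\lambda$. We call the second coordinate of a particle its \emph{amplitude}. The suspension of $T\times\mathrm{Id}$ is $K$ by Lemma~\ref{lem:K}. For the measures $\lambda$ used below,
\[
V_t=\sum_{(p,r)}r\,f(T^tp)
\]
is a stationary infinitely divisible process. It is a factor of this suspension.

For a real process $X$ and a threshold $\tau>0$, define a factor $\widehat Y$ as follows. Put $\widehat Y_0=a\in A_0$ if
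\[
\{s\in[-q_0,q_0]:|X_s-X_{s-1}|>\tau\}=\{0,a\},
\]
and put $\widehat Y_0=*$ if there is no such $a$. The increments of $V$ in this range involve only emissions in $I=[-2q_0,q_0]$. Each particle emits at most once in $I$, because $|I|=L$. An emission of type $a$ at time $t$ contributes increments at $t$ and $t+a$ only. If $\widehat Y_0$ is computed from one such pair of large increments, then it equals $a$ for $t=0$ and $*$ for $t\ne0$.

In both parts of the theorem we shall arrange, with $\kappa\le1/L$ independent of $\theta$, that
\begin{equation}\label{eq:dec}
\Prob(\widehat Y_0\ne Y_0)\le\kappa/10,
\end{equation}
where $Y$ is the emission process of a Poisson process of intensity $\kappa m_1$. By Proposition~\ref{prop:sep}, the ergodic theorem, and the triangle inequality, the processes $\widehat Y$ are then $(\kappa/5)$-separated. Lemma~\ref{lem:sep} completes the proof.

\begin{proof}[Proof of part (a)]
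Let $\lambda_F$ be the L\'evy measure of $F$, and choose $\tau$ with $\lambda_F(|r|>2\tau)>0$. Let $\lambda$ be the restriction of $\lambda_F$ to $\{|r|>2\tau\}$, rescaled to have mass $\kappa$. Take $\kappa\le1/(20L^2)$ so small that $\frac{q_0+1}{2}\lambda\le\lambda_F$. Then $F$ is the convolution of the law of $V_0$ with an infinitely divisible law $F'$.

Let $(\Gamma_s)_{s\in\R}$ be an independent L\'evy process whose unit increments have law $F'$. For a positive integer $H$ put
\[
\eta_t=\Gamma_{1+t/H}-\Gamma_{t/H},\qquad X_t=V_t+\eta_t .
\]
The process $X$ is stationary and infinitely divisible with marginal $F$. It is a factor of the product of a $K$-automorphism and a Bernoulli shift, so it is $K$.

We have $\widehat Y_0=Y_0$ unless two particles emit in $I$ or $|\eta_s-\eta_{s-1}|>\tau$ for some $s\in I$. The first event has probability at most $(L\kappa)^2\le\kappa/20$. The probability of the second tends to $0$ as $H\to\infty$. This gives \eqref{eq:dec}.
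\end{proof}

\begin{proof}[Proof of part (b)]
Let $d\lambda=\frac\alpha2|r|^{-1-\alpha}dr$, and sum the series for $V_t$ in order of decreasing $|r|$. Then $X=V$ is symmetric $\alpha$-stable and $K$. Let $Y$ be the emission process of the particles with $|r|>\tau$, so that $\kappa=\tau^{-\alpha}$.

Fix $0<\delta<1/2$ and let $\tau\to\infty$. The amplitudes of the particles emitting in $I$ form a Poisson process of intensity $L\lambda$. Consider three events concerning these particles.
\begin{enumerate}
\item Two of them have $|r|>\tau^{3/4}$. This has probability $O(\tau^{-3\alpha/2})$.
\item One of them has $(1-\delta)\tau\le|r|\le(1+\delta)\tau$. This has probability at most $C\delta\tau^{-\alpha}$, where $C$ does not depend on $\delta$ or $\tau$.
\item Those with $|r|\le\tau^{3/4}$ contribute more than $\delta\tau$ in absolute value to some increment in $[-q_0,q_0]$. Such a contribution is symmetric, and its $j$th cumulant is $O(\tau^{3j/4})$. Its eighth moment is therefore $O(\tau^6)$, and the event has probability $O(\tau^{-2})$.
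\end{enumerate}
Outside these events, an increment in $[-q_0,q_0]$ exceeds $\tau$ in absolute value exactly when it involves a particle with $|r|>\tau$, and at most one such particle emits in $I$. So $\widehat Y_0=Y_0$. Hence $\Prob(\widehat Y_0\neq Y_0)\le(C\delta+o(1))\kappa$, uniformly in $\theta$. We obtain \eqref{eq:dec} by taking $\delta$ small and then $\tau$ large.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:C}

Fix $\kappa=1/L$, and let all $R\in\mathcal E$ act on the same space $(Z,\nu)$. The spaces $\Omega$ are Borel subsets of one Polish space. The measures and the transformations depend in a Borel way on $(R,\theta)$. Identifying each non-atomic Poisson law with Lebesgue measure through its distribution function, we obtain a Borel map $(R,\theta)\mapsto T_*^{R,\theta}\in\mathcal P$.

If $R\cong R'$, then $T^{R,\theta}\cong T^{R',\theta}$ for all $\theta$, and the suspensions are isomorphic. It remains to define $\Theta(R)$ and prove the converse.

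We call two particles \emph{partners} if their $k$-types agree for all large $k$. The types of a point are independent and uniform, so almost surely no two distinct particles of one Poisson process are partners.

\emph{Outline of Proof:} A finite code applied to $\omega$ has no access to the bit $\theta_k(a)$ unless the type $a$ occurs nearby in $\omega$. An isomorphism must produce the correct bits, so it can only display types that occur nearby (Lemma~\ref{lem:present}). Feldman patterns show that such a coincidence of types persists at all higher levels (Lemma~\ref{lem:persist}). Hence every particle has a partner, and an ergodicity argument then extracts an isomorphism between the marks.

\subsection{The sets $\Theta(R)$}
For an integer $g\ge1$, call a particle \emph{$g$-visible} if $h<2\sum_{i\le g}\ell_i$. These particles form a set of finite measure. The \emph{$g$-view} of $\omega$ is the finite set of tuples $(b,j_1,\dots,j_g,a_g,h,z)$ of its $g$-visible particles. Its law does not depend on $R$ or $\theta$. For fixed $\theta$, the $\sigma$-algebras generated by the $g$-views increase to the whole $\sigma$-algebra.

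For each $g$, fix a countable family of $\Lambda$-valued Borel functions of the $g$-view that is dense for convergence in probability. We call these functions \emph{codes}. A code defines a process $U_t$ by evaluation at $T_*^t\omega$.

Fix a code. Let $k>g$ be so large that $2\sum_{i\le g}\ell_i\le\ell_k$, and let $J=[0,\ell_k)$. A type $a\in A_k$ is \emph{present} if it is the $k$-type of a particle that is $g$-visible at some time in $J$. In that case $\omega$ has an emission of $k$-type $a$ at a time in $[-\ell_k,\ell_k)$.

For each word $w\in\Lambda^J$, choose once and for all a $k$-scene $\widehat{\mathcal C}(w)$ that minimizes
\[
\Ham(Y(\mathcal C)|_J,w)+\cost(\mathcal C).
\]
The minimum exists because these values are nonnegative rationals with a common denominator. Let $\widehat{\mathcal C}=\widehat{\mathcal C}(U|_J)$. At each $t\in J$ with $Y(\widehat{\mathcal C})_t\ne*$, the \emph{guess} is the index of the $k$-block of $\widehat{\mathcal C}$ emitting at $t$. Define two expected proportions of times $t\in J$:
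\begin{itemize}
\item $v_k$ counts those at which there is a guess whose type is not present;
\item $w_k$ counts those at which there is a guess, of some type $a$, whose bit differs from $\theta_k(a)$.
\end{itemize}
Both are Borel functions of $(R,\theta)$. We let $\Theta(R)$ be the set of $\theta$ such that, for every code,
\begin{equation}\label{eq:good}
\liminf_{k\to\infty}\,(v_k-2w_k)\le0 .
\end{equation}

\begin{lem}\label{lem:full}
$\Theta(R)$ has full measure.
\end{lem}

\begin{proof}
Fix a code and all coordinates of $\theta$ except $\theta_k$. Use the coordinates of Remark~\ref{rem:coord}. The evolution of $\omega$ and the set of present types do not depend on $\theta_k$. The word $U|_J$, and hence every guess, depends on $\theta_k$ only through the bits of the present types. Given $\omega$ and these bits, a guess whose type is not present has the wrong bit with probability $1/2$. Thus the average of $v_k-2w_k$ over $\theta_k$ is at most $0$.

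These functions are uniformly bounded. Approximating by cylinder sets, we get $\limsup_k\int_E(v_k-2w_k)\le0$ for every measurable $E\subset\Theta$. By Fatou's lemma, the set where \eqref{eq:good} fails is null.
\end{proof}

\subsection{Isomorphisms match particles}
Let $\theta\in\Theta(R)\cap\Theta(R')$, and let $\Phi$ be an isomorphism from $T_*^{R,\theta}$ to $T_*^{R',\theta}$. Write $\omega'=\Phi(\omega)$, and let $Y'$ be its emission process. Let $G_k$ be the event that $Y'_0\ne*$ and that some emission of $\omega$ at a time in $[-2\ell_k,2\ell_k]$ has the same $k$-type as the emission of $\omega'$ at time $0$.

\begin{lem}\label{lem:present}
$\Prob(G_k)\ge\kappa/4$ for infinitely many $k$.
\end{lem}

\begin{proof}
Choose a code with $\Prob(U_0\ne Y'_0)\le\kappa/64$. Let $\mathcal C'=\mathcal C(\omega')$ be the true $k$-scene on $J=[0,\ell_k)$. Call $t\in J$ an \emph{error} if either $Y'_t\neq Y(\widehat{\mathcal C})_t$, or both differ from $*$ and the guess is not the true index.

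Apply Lemma~\ref{lem:scene} to the pairs $(t,t)$ with $Y'_t=Y(\widehat{\mathcal C})_t\ne*$. The number of errors is at most
\[
\Ham(Y',U)+\Ham(U,Y(\widehat{\mathcal C}))+\cost(\mathcal C')+\cost(\widehat{\mathcal C}),
\]
with all names restricted to $J$. By minimality of $\widehat{\mathcal C}$, this is at most $2\big(\Ham(Y',U)+\cost(\mathcal C')\big)$. By Lemma~\ref{lem:cost}, the expected proportion of errors is at most $\kappa/16$.

A guess with the wrong bit is an error, so $w_k\le\kappa/16$. By \eqref{eq:good}, we have $v_k\le3\kappa/16$ for infinitely many $k$. For these $k$, consider the times $t\in J$ at which $Y'_t\ne*$, there is no error, and the guessed type is present. By \eqref{eq:rate}, their expected proportion is at least $\kappa/2-\kappa/16-3\kappa/16=\kappa/4$. At each such time $T_*^t\omega\in G_k$, and the lemma follows by stationarity.
\end{proof}

Call an emission of $\omega'$ \emph{$k$-bad} if some emission of $\omega$ within time $2\ell_k$ of it has the same $k$-type and a different $(k+1)$-type. Let $B_k$ be the event that there is a $k$-bad emission at time $0$.

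\begin{lem}\label{lem:persist}
$\sum_k\Prob(B_k)<\infty$.
\end{lem}

\begin{proof}
Call a $(k+1)$-block $C'$ of $\omega'$ \emph{quiet} if at most $2^k$ of the $(k+1)$-blocks of $\omega$ emit within time $2\ell_k$ of an emission of $C'$. Suppose $C'$ emits at time $0$. By (E2), all these blocks of $\omega$ then emit in $[-H,H]$, where $H=2(k+2)\ell_{k+1}$. By (E3) and Markov's inequality, the probability that a block that is not quiet emits at time $0$ is at most $(6k+11)2^{-k}$.

Now let $C'$ be quiet, and let $C$ be a $(k+1)$-block of $\omega$ of a different type. Consider the children $c'$ of $C'$ for which some child $c$ of $C$ has the same type as $c'$ and emits within time $2\ell_k$ of an emission of $c'$. Choose one such $c$ for each $c'$. By (E2), the first emissions of $c$ and $c'$ are at most $(2k+2)\ell_k$ apart. By (E1), the first emissions of different children of $C'$ are at least $\ell_k$ apart.

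If we keep every $(4k+5)$th of these children $c'$, the corresponding children $c$ are therefore strictly increasing. They give a common subsequence of two different patterns. By Lemma~\ref{lem:F}, there are at most $(4k+5)\cdot2N_{k+1}/q_k$ such children $c'$ in all.

Thus the proportion of $k$-bad emissions in a quiet block is at most $2^k(8k+10)/q_k$. Emissions occur at rate $\kappa\le1$, so stationarity gives
\[
\Prob(B_k)\le(6k+11)2^{-k}+2^k(8k+10)/q_k .
\]
This is summable because $q_k\ge8^k$.
\end{proof}

\begin{prop}\label{prop:partner}
Almost surely, the partner relation is a bijection between the particles of $\omega$ and those of $\omega'$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:present} and \ref{lem:persist}, with positive probability $G_k$ occurs for infinitely many $k$ while $B_k$ occurs for only finitely many. On this event, choose $k$ such that $G_k$ occurs and no $B_i$ with $i\ge k$ occurs. The two emissions in the definition of $G_k$ are within time $2\ell_i$ of each other for all $i\ge k$. By induction, they have the same $i$-type for all $i\ge k$. So some particle of $\omega'$ has a partner in $\omega$.

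By Fact~\ref{mecke}, the set of pairs $(p',\omega'-\delta_{p'})$ such that $p'\in\omega'$ has a partner in $\Phi^{-1}(\omega')$ has positive product measure. This set is invariant under $T^{R',\theta}\times T_*^{R',\theta}$, which is ergodic by Fact~\ref{mult}. Hence almost surely every particle of $\omega'$ has a partner. The same argument applies to $\Phi^{-1}$, since $\theta\in\Theta(R')$. We have already observed that partners are unique.
\end{proof}

\subsection{Completion of the proof}
Write $T=T^{R,\theta}$. Let $p\in\omega$ have mark $z$, and let its partner $p'\in\omega'$ have mark $z'$. Put
\[
\varphi(p,\omega-\delta_p)=(R')^{d(p',p)}z'.
\]
By Fact~\ref{mecke}, $\varphi$ is defined almost everywhere for $m\times\Prob$. Partners remain partners under the dynamics, and $d$ is additive. Therefore
\begin{equation}\label{eq:equi}
\varphi(Tp,T_*\omega)=(R')^{d(p,Tp)}\varphi(p,\omega).
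\end{equation}

Write $p=(\bar p,z)$, where $\bar p$ consists of all coordinates except the mark. Let $\widetilde T$ be the transformation of Section~\ref{sec:con} in which $R$ is replaced by the translation of $\Z$. By \eqref{eq:equi}, for almost every $z$ the function
\[
(\bar p,n,\omega)\longmapsto(R')^{-n}\varphi\big((\bar p,R^nz),\omega\big)
\]
is invariant under $\widetilde T\times T_*$. This product is ergodic by Fact~\ref{mult}, so the function is almost everywhere equal to a constant $\psi(z)$. Taking $n=0$ and $n=1$, we get $\varphi=\psi(z)$ and $\psi\circ R=R'\circ\psi$.

In the same way, $\Phi^{-1}$ gives a map $\psi'$ with $\psi'\circ R'=R\circ\psi'$. For partners $p,p'$ and $j=d(p',p)$, we have almost surely
\[
\psi(z)=(R')^{j}z',\qquad\psi'(z')=R^{-j}z .
\]
Hence $\psi'(\psi(z))=z$, and likewise $\psi(\psi'(z'))=z'$.

Finally, almost surely no mark of $\omega'$ lies in a given $R'$-invariant null set. So the $R'$-invariant probability measure $\psi_*\nu$ is absolutely continuous with respect to $\nu$. Since $R'$ is ergodic, $\psi_*\nu=\nu$. Thus $\psi$ is an isomorphism between $R$ and $R'$, and Theorem~\ref{C} is proved. \qed

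\end{document}
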